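\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\torh}{{\mathfrak h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Scal}{\mathit{Scal}}
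\newcommand{\DF}{\mathrm{DF}}
\newcommand{\Mab}{\mathbf{M}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\genus}{{\boldsymbol g}}

\begin{document}

\title[K-stability and extremal Sasaki metrics]{K-stability and extremal Sasaki metrics\\ over blown-up ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Apostolov and Calderbank characterized the extremal Reeb fields on circle bundles over minimal ruled surfaces $P(\cO\oplus\cL)$, and suggested a link with K-stability of the K\"ahler cone. For a base of positive genus, we extend their theorem to all blow-ups at fixed points in distinct fibres, and determine this link exactly. An extremal Sasaki metric exists if and only if an explicit function is positive on an interval, while the cone is relatively K-polystable if and only if this function is positive at the rational points. These conditions agree for quasi-regular Reeb fields, but not in general. We construct a K-polystable cone whose $5$-dimensional link has no compatible Sasaki metric of constant scalar curvature and, using further blow-ups, a smooth polarized surface which is relatively K-polystable but has no extremal K\"ahler metric. Thus the Sasakian and the relative Yau--Tian--Donaldson conjectures both fail in the lowest possible dimension.
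\end{abstract}

\maketitle

\section*{Introduction}

Calabi's problem~\cite{calabi} asks which K\"ahler classes contain an extremal metric. In its Sasakian version~\cite{BGS}, one fixes a Reeb field $\xi$ and a transversal holomorphic structure, and looks for a compatible Sasaki structure whose transversal scalar curvature is a Killing potential. We call $\xi$ \emph{extremal} if there is one. Metrics of constant scalar curvature (CSC) are a special case.

Apostolov and Calderbank~\cite{AC} showed how to study this problem on a smooth K\"ahler manifold even when $\xi$ is irregular. Let $(M,L)$ be a polarized manifold of complex dimension $m$, and $N$ the associated circle bundle, with regular Reeb field $\chi$. A Reeb field $\xi$ commuting with $\chi$ corresponds to a positive Killing potential $f$ of the K\"ahler metric $g$ on $M$. By \cite[Thm.~1]{AC}, the Sasaki structure defined by $\xi$ is extremal if and only if $g$ is $(f,m+2)$-extremal. Here $g$ is \emph{$(f,\nu)$-extremal} if
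\[
\Scal_{f,\nu}(g)=f^2\Scal(g)-2(\nu-1)f\Delta_gf-\nu(\nu-1)|df|_g^2
\]
is a Killing potential. From this they deduced a Yau--Tian--Donaldson correspondence for minimal ruled surfaces $P(\cO\oplus\cL)$ \cite[Thm.~2]{AC}: an extremal structure exists precisely when a certain quartic is positive on an interval. Following~\cite{AMT}, they call this condition \emph{analytic} relative K-stability with respect to \emph{admissible} test configurations, and they suggest a link with K-stability of the cone $Y=\operatorname{Spec}\bigoplus_kH^0(M,kL)$.

One would like to remove both qualifications, and to prove that
\begin{equation}\tag{YTD}
\xi\text{ is extremal}\iff(Y,\xi)\text{ is relatively K-polystable}.
\end{equation}
For $\xi=\chi$ this is Sz\'ekelyhidi's conjecture~\cite{Sz}. The Sasakian versions come from Collins--Sz\'ekelyhidi~\cite{CSz} in the CSC case and from Boyer--van Coevering~\cite{BV} in general.

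Much has been learned since. Apostolov, Calderbank and Legendre~\cite{ACL} extended \cite[Thm.~2]{AC} to admissible $\C P^1$-bundles, and identified weighted and conical stability on smooth test configurations. Following~\cite{CC,AJL,BJ}, Trusiani~\cite{Tru} and Jubert--Pan~\cite{JP} have proved that $\xi$ is extremal if and only if $(M,L)$ is \emph{uniformly} weighted K-stable. That condition involves all equivariant test configurations, and has been made effective in cases such as projective bundles over curves~\cite{JY}. In the other direction, it was observed in~\cite{ACGT}, and in~\cite{ACL} for Sasaki manifolds, that an irrational double root of the extremal polynomial obstructs existence but escapes the obvious algebraic test configurations. Liu~\cite{Liu} has now proved that a polarized fivefold with such a root is K-polystable, so that (YTD) fails in Sasaki dimension $11$. To our knowledge, no counterexample of lower dimension was known. This paper concerns Sasaki dimension $5$.

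Throughout, $B$ is a compact Riemann surface of genus $\genus\geq1$. The surface $M$ is obtained from $P(\cO\oplus\cL)\to B$ by successively blowing up fixed points of the fibrewise circle action, and $L$ is any polarization of $M$. We say that $M$ is \emph{simple} if at most one blow-up is made in each fibre. Since $M$ is not toric, the circle action and $\chi$ generate a maximal torus $\T$ of automorphisms of $Y$, of rank $2$.

Choose an invariant K\"ahler form $\omega\in2\pi c_1(L)$, with momentum map $\mu\colon M\to I=[0,r]$. The Reeb fields $\xi$ in the Lie algebra of $\T$ correspond to the positive affine functions $f$ on $I$. For a regular value $z$, let $2\pi p(z)$ be the area of $M_z=\mu^{-1}(z)/\Sph^1$, and $\sigma(z)$ its orbifold Euler characteristic. Then $p$ is concave, piecewise linear and positive on $I$, and $\sigma$ is piecewise constant. If $M$ is simple, then $\sigma=2-2\genus$, and $p$ is an affine function minus $\sum_i(z-z_i)_+$, with one term for each blow-up.

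\begin{defn} There is a unique affine function $\ell$ such that, with $v=f^{-3}$ and $w=\ell f^{-5}$, the problem
\begin{equation}\label{eq:F}
F''=\sigma v-wp,\qquad F(0)=F(r)=0,\qquad F'(0)=(vp)(0),\quad F'(r)=-(vp)(r)
\end{equation}
has a solution $F\in C^1(I)$. We call $F$ the \emph{extremal function} of $(M,L,\xi)$.
\end{defn}

The function $f^3F$ is piecewise polynomial of degree $\leq4$. For minimal $M$ it is, up to normalization, the quartic of~\cite{AC}. Our first result solves both the existence problem and the stability problem.

\begin{thm}\label{thm:criterion} Let $M$ be simple, and let $L$ and $\xi$ be arbitrary.
\begin{enumerate}
\item $\xi$ is extremal if and only if $F>0$ on $(0,r)$.
\item $(Y,\xi)$ is relatively K-polystable if and only if $F>0$ on $(0,r)\cap\Q$.
\item If $\xi$ is quasi-regular, these conditions are equivalent, so \textup{(YTD)} holds.
\end{enumerate}
Parts \textup{(i)} and \textup{(ii)} also hold for non-simple $M$, provided that $\ell\leq0$ on $I$.
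\end{thm}

\begin{cor}\label{cor:elliptic} If $M$ is simple and $B$ is elliptic, then $\xi$ is extremal for every $L$ and $\xi$. In particular, $c_1(L)$ contains an extremal K\"ahler metric for every $L$.
\end{cor}

The metrics on the blow-ups are not given by the Calabi ansatz. When $\ell$ is constant they are conformally Einstein--Maxwell, and when $\ell=0$ and $f=1$ they are scalar-flat, as in LeBrun's construction~\cite{LeB2}. Our second result shows that both hypotheses of (iii), simplicity and quasi-regularity, are needed.

\begin{thm}\label{thm:counter} In each of the following classes there are $(M,L,\xi)$ such that $(Y,\xi)$ is relatively K-polystable, but $\xi$ is not extremal.
\begin{enumerate}
\item $M=P(\cO\oplus\cL)$, for any given $B$ of genus $\geq2$ and any $\cL$ of positive degree.
\item $\xi=\chi$ and $B$ is elliptic. Thus $(M,L)$ is a relatively K-polystable smooth polarized surface with no extremal K\"ahler metric in $c_1(L)$.
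\item $M$ is simple and the Futaki invariant of $\xi$ vanishes. Thus $(Y,\xi)$ is a K-polystable cone whose $5$-dimensional link has no compatible CSC Sasaki metric.
\end{enumerate}
\end{thm}

By (i), the word ``analytic'' cannot be removed from \cite[Thm.~2]{AC}. The dimensions are optimal, since the Calabi problem is always solvable on Riemann surfaces and on Sasaki $3$-manifolds (see~\cite{BG}). In (i) and (iii), $\xi$ generates $\T$, so every test configuration of $(Y,\xi)$ is $\T$-equivariant.

The idea of using an irrational double root belongs to~\cite{ACGT}. Our description of test configurations is that of Altmann--Hausen and Ilten--S\"uss~\cite{AH,IS1,IS2}, and the computation of their invariants is modelled on Donaldson's toric one~\cite{Don}. The new ingredients are the estimates of Section~\ref{s:stability}, which control the degenerations concentrated in fibres, and the constructions of Section~\ref{s:examples}. The preprints~\cite{Tru,JP} are used only to produce metrics, and Theorem~\ref{thm:counter} does not depend on them. We do not treat $\genus=0$. Nor do we decide whether a K-polystable smooth surface must carry a CSC K\"ahler metric: in (ii) the Futaki invariant is nonzero.

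In Section~\ref{s:function} we extend \cite[Thm.~1]{AC} to arbitrary weights, and show that positivity of $F$ is necessary for existence. Section~\ref{s:tc} computes the Donaldson--Futaki invariants of all normal $\T$-equivariant test configurations. Theorem~\ref{thm:criterion} is proved in Section~\ref{s:stability}, and Theorem~\ref{thm:counter} in Section~\ref{s:examples}.

\section{Weighted curvature and the extremal function}\label{s:function}

\subsection{Change of Reeb field}

For a torus action with momenta $\mu=(\mu_a)$ and a smooth function $v$, Lahdili's weighted scalar curvature~\cite{Lah} is
\[
\Scal_v(g)=v(\mu)\Scal(g)+2\Delta_g v(\mu)+\textstyle\sum_{a,b}v_{ab}(\mu)\,g(d\mu_a,d\mu_b).
\]
For $v=f^{1-\nu}$ it equals $f^{-1-\nu}\Scal_{f,\nu}(g)$. We first record that the correspondence of~\cite{AC} holds for all weights, although only $\nu=4$ is needed later.

Let $N$ be a strictly pseudoconvex CR $(2m+1)$-manifold, and $\torh$ an abelian algebra of CR vector fields, viewed as sections of the quotient of $TN$ by the contact distribution. A positive $\chi\in\torh$ has a transversal K\"ahler metric $g_\chi$, with momentum map $\mu_\chi\colon N\to\torh^*$ given by $\langle\mu_\chi,a\rangle=a/\chi$.

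\begin{prop} Let $\chi,\xi\in\torh$ be positive, and let $v$ be smooth and homogeneous of degree $-m-1$ on an open cone containing $\mu_\chi(N)$. Then
\begin{equation}\label{eq:twist}
\Scal_v(g_\xi)=(\xi/\chi)^{m+2}\Scal_v(g_\chi).
\end{equation}
In particular, for any $\nu\in\R$, $g_\chi$ is $(\xi/\chi,\nu)$-extremal if and only if $u^{-1}\Scal_u(g_\xi)$ is a Killing potential of $g_\xi$, where $u=(\chi/\xi)^{\nu-m-2}$.
\end{prop}

\begin{proof} Fix a point of $N$. If $a\in\torh$ is positive there and $v=a^{-m-1}$, then \cite[Lemma~3]{AC} gives $\Scal_v(g_\chi)=(a/\chi)^{-m-2}\Scal(g_a)$, and likewise for $\xi$. So \eqref{eq:twist} holds for these $v$. Both sides depend linearly on the $2$-jet of $v$. In an affine chart centred at the image of the point, the $2$-jets of the functions $(1+l)^{-m-1}$, with $l$ linear, span all $2$-jets. This proves \eqref{eq:twist}. For $v=\xi^{1-\nu}\chi^{\nu-m-2}$ it reads $u^{-1}\Scal_u(g_\xi)\,\xi=\Scal_{\xi/\chi,\nu}(g_\chi)\,\chi$. Either extremality condition says that this section is a CR vector field.
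\end{proof}

We return to surfaces. By \cite[Prop.~1]{ACL}, $\xi$ is extremal if and only if $2\pi c_1(L)$ contains an $(f,4)$-extremal metric. Such a metric is $\Sph^1$-invariant if $f$ is nonconstant, and may be taken so by Calabi's theorem otherwise. Then $\Scal_{f,4}$ is affine in $\mu$, since a hamiltonian action of a $2$-torus would make $M$ simply connected.

\subsection{Surfaces with a circle action}

Each fibre of $M\to B$ is a chain of rational curves joining the two fixed sections, and a component of multiplicity $m$ has generic isotropy of order $m$. The ring $R=\bigoplus_kH^0(M,kL)$ has weight spaces
\[
R_{k,j}=H^0\bigl(B,\lfloor k\Psi(j/k)\rfloor\bigr),\quad 0\leq j\leq kr,\qquad \Psi(z)=\textstyle\sum_{x\in B}\Psi_x(z)\,x,
\]
where the $\Psi_x$ are concave and piecewise linear, and almost all vanish~\cite{IS1}. The intervals of linearity of $\Psi_x$ are the momentum images of the components of the fibre over $x$. On each of them, the linear form $k\Psi_x(j/k)$ on $\Z^2$ has denominator $m_x(z)$, the multiplicity of the component. We have
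\[
p=\deg\Psi,\qquad \sigma=2-2\genus-\textstyle\sum_x(1-1/m_x).
\]
Up to an affine function with integer coefficients, a fibre blown up once has $\Psi_x=-(z-a)_+$. If its node is then blown up, $\Psi_x=-\frac12(z-a)_+-\frac12(z-b)_+$ for some $a<b$, and $m_x=2$ on $(a,b)$.

\begin{lemma}\label{l:realize} Let $p>0$ and $\sigma$ be functions on $[0,r]$ of the form
\[
p=p_0-\sum_i\kappa_i(z-z_i)_+-\sum_j\nu_j\bigl((z-a_j)_++(z-b_j)_+\bigr),\qquad
\sigma=\sigma_0-\sum_j\nu_j1_{(a_j,b_j)},
\]
with $p_0$ affine, $\kappa_i,\nu_j>0$, $\sigma_0\leq0$, corners in $(0,r)$, and all numbers rational. Then for some positive integers $n,c$, the functions $nc\,p(z/c)$ and $n\sigma(z/c)$ on $[0,cr]$ come from a polarized surface $(M,L)$. If there are no terms $\nu_j$, then $M$ is simple, and if $\sigma_0=0$, then $B$ is elliptic. When $f$ is replaced by $f(z/c)$, the solution $(F,\ell)$ of \eqref{eq:F} becomes $(nc^2F(z/c),\,c^{-1}\ell(z/c))$.
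\end{lemma}

\begin{proof} Take $n$ and $c$ sufficiently divisible, and $B$ with $2-2\genus=n\sigma_0$. Start from a line bundle on a minimal surface with $\deg\Psi=nc\,p_0(z/c)$. Blow up $n\kappa_i$ fibres once and $2n\nu_j$ fibres twice, and subtract the multiples of the exceptional curves which put the corners at the required places. The resulting $L$ has $L^2>0$ and positive degree on every invariant curve. Every curve degenerates to an invariant cycle, so $L$ is ample. The last claim follows by substitution.
\end{proof}

\subsection{The extremal function}

Write $\int_{\partial I}u=u(0)+u(r)$, and set
\[
\Lambda(u)=\int_{\partial I}vpu+\int_I(\sigma v-wp)u\,dz.
\]
Problem \eqref{eq:F} is solvable if and only if $\Lambda$ vanishes on affine functions, and this determines $\ell$. For continuous piecewise linear $u$, integration by parts then gives
\begin{equation}\label{eq:parts}
\Lambda(u)=\int F\,u'',
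\end{equation}
where $u''$ is a measure on $(0,r)$. The problem is projectively invariant, in the following sense.

\begin{lemma}\label{l:chart} Let $f_*=\alpha_0z+\alpha_1(r-z)$ with $\alpha_0,\alpha_1>0$, and let $t=\alpha_0z/f_*\in[0,1]$. Regard $\tilde p=p/f_*$, $\tilde f=f/f_*$, $\tilde\ell=\ell/f_*$ and $\tilde F=(r\alpha_0\alpha_1)^2F/f_*$ as functions of $t$. Then $\tilde p$ is concave and piecewise linear, $\tilde f$ and $\tilde\ell$ are affine, and \eqref{eq:F} is equivalent to
\begin{gather*}
\tilde F''=\sigma\tilde f^{-3}-\tilde\ell\tilde p\tilde f^{-5},\qquad\tilde F(0)=\tilde F(1)=0,\\
\tilde F'(0)=\alpha_0(\tilde p\tilde f^{-3})(0),\qquad\tilde F'(1)=-\alpha_1(\tilde p\tilde f^{-3})(1).
\end{gather*}
\end{lemma}

\begin{proof} We have $dt/dz=r\alpha_0\alpha_1f_*^{-2}$, and hence $\frac{d^2}{dt^2}(u/f_*)=(r\alpha_0\alpha_1)^{-2}f_*^3\,u''(z)$ for any $u$.
\end{proof}

Taking $f_*=f$ gives $\tilde f=1$, so that $\tilde F$ is piecewise polynomial of degree $\leq4$.

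\subsection{A necessary condition}

Let $K$ generate the circle action, and let $\omega_z$ be the reduced form on $M_z$.

\begin{prop}\label{p:necessary} Suppose that an $\Sph^1$-invariant K\"ahler metric on $M$, with K\"ahler form $\omega$ and any compatible complex structure, is $(f,4)$-extremal. Then
\[
F(z)=\frac{v(z)}{4\pi}\int_{M_z}|K|^2\,\omega_z,
\]
and so $F>0$ on $(0,r)$.
\end{prop}

\begin{proof} Where the action is free, the metric has LeBrun's local form~\cite{LeB1}
\[
g=W\bigl(dz^2+e^u(dx^2+dy^2)\bigr)+W^{-1}\vartheta^2,\qquad z=\mu,\quad W^{-1}=|K|^2,
\]
with $\omega_z=We^u dx\wedge dy$. Moreover $We^u\Scal=-u_{xx}-u_{yy}-(e^u)_{zz}$ and $We^u\Delta\mu=-(e^u)_z$. Therefore
\[
We^u\,\Scal_v=-v(u_{xx}+u_{yy})-(ve^u)_{zz}.
\]
By hypothesis $\Scal_v=2\ell_1f^{-5}$ for some affine function $\ell_1$. Put $A(z)=\frac1{4\pi}\int_{M_z}|K|^2\omega_z$. We integrate over $M_z$, applying the Gauss--Bonnet theorem to the orbifold metric $e^u(dx^2+dy^2)$. At regular values this gives
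\[
(vA)''=\sigma v-\ell_1f^{-5}p,\qquad A'=-\frac1{4\pi}\int_{M_z}\Delta\mu\;\omega_z.
\]
In equivariant Darboux coordinates, the part of $M_z$ within distance $\eps$ of an isolated fixed point has area $O(\eps^2)$, uniformly in $z$. Hence $A$ and $A'$ extend continuously to $I$. On the fixed sections $K=0$ and $\Delta\mu=\mp2$, so $A(0)=A(r)=0$, $A'(0)=p(0)$ and $A'(r)=-p(r)$. Thus $(vA,\ell_1)$ solves \eqref{eq:F}. Finally, $A>0$ on $(0,r)$, since each such level contains free orbits.
\end{proof}

\begin{rem} In \cite[Thm.~2]{AC} the contact structure is fixed and the $\T$-invariant CR structure varies. Theorem~\ref{thm:criterion}(i) holds in that formulation too. Necessity is Proposition~\ref{p:necessary}, which allows any compatible complex structure. Sufficiency follows from our formulation by the equivariant Gray--Moser theorem.
\end{rem}

\section{Test configurations}\label{s:tc}

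\subsection{Description by concave functions}

A $\T$-equivariant test configuration of $Y$ is a decreasing multiplicative filtration $(\cF^\lambda R)_{\lambda\in\Z}$, compatible with the bigrading and trivial on $R_{0,0}$, whose Rees algebra is finitely generated. As usual we require the Rees algebra to be normal. Adding an integral linear form in $(k,j)$ to the index $\lambda$ is called \emph{twisting}. The twists of the trivial filtration are the product configurations. After twisting, we always assume that $\cF^0R=R$ and that the function $G$ below is positive.

\begin{lemma}\label{l:tc} There are a concave function $G$ on $I$ and functions $h_x\geq0$ on $\{(z,y):z\in I,\ y\leq G(z)\}$, all rational and piecewise linear, with almost all $h_x$ zero, such that
\[
\cF^\lambda R_{k,j}=H^0\Bigl(B,\Bigl\lfloor k\sum_x\bigl(\Psi_x(j/k)-h_x(j/k,\lambda/k)\bigr)x\Bigr\rfloor\Bigr)
\]
for $\lambda\leq kG(j/k)$, and $\cF^\lambda R_{k,j}=0$ otherwise. Each $\Psi_x-h_x$ is concave, and $h_x=0$ for $y\leq0$. The function $D=p-\sum_xh_x$ is nonnegative, and positive in the interior. Conversely, all such data with $D>0$ define a test configuration.
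\end{lemma}

\begin{proof} The Rees algebra is a normal $\Z^3$-graded subalgebra of $\C(B)[\Z^3]$, with field of invariants $\C(B)$ and degree zero part $\C$. By \cite[Thms.~3.1 and~3.4]{AH}, such algebras are the section rings of proper polyhedral divisors on $B$. These are concave, homogeneous, rational piecewise linear maps from the weight cone to divisors on $B$, which are semiample, and of positive degree in the interior. The weight cone is the cone over $\{y\leq G(z)\}$. For $\lambda\leq0$, the divisor has the same sections in all multiples as the ample divisor $k\Psi(j/k)$, so the two are equal. Finally, $h_x$ is convex in $y$ and vanishes for $y\leq0$, so it is nonnegative.
\end{proof}

In particular $\partial_yh_x\geq0$, and $\partial_yh_x>0$ wherever $h_x>0$. We put
\[
U_x(z)=\int_0^{G(z)}h_x(z,y)\,dy,\qquad \phi_x(z)=\bigl|\{y\leq G(z):h_x(z,y)>0\}\bigr|,
\]
so that $0\leq U_x\leq p\phi_x$.

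\subsection{The Donaldson--Futaki invariant}

The weight character of the test configuration has an expansion
\begin{equation}\label{eq:character}
\sum_{k,j}\sum_{\lambda\geq1}e^{-tkf(j/k)}\dim\cF^\lambda R_{k,j}=6b_0t^{-4}+2b_1t^{-3}+o(t^{-3})\qquad(t\to0).
\end{equation}
Here $b_0=\iint f^{-4}D$, and double integrals are over $0\leq y\leq G(z)$. The invariant of~\cite{CSz} is a constant multiple of $b_0$, minus $b_1$. The relative invariant of~\cite{Sz,BV} is obtained by subtracting an inner product with an element of the Lie algebra of $\T$, chosen to make the result vanish on products. These inner products have the form $\iint lf^{-5}D$ with $l$ affine. Up to a positive factor, the relative invariant is therefore
\[
\DF=\iint wD-2b_1,
\]
since, by the formula below, this expression vanishes on products. It is unchanged by twisting. The Futaki invariant of $\xi$ vanishes exactly when $\ell$ is a multiple of $f$, and then $\DF$ is the invariant of~\cite{CSz}.

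We say that $(Y,\xi)$ is \emph{relatively K-polystable} if $\DF\geq0$ on all the test configurations above, with equality only for products. For $\xi=\chi$, this condition for $L$ and its multiples is the relative K-polystability of $(M,L)$. Replacing $L$ by a multiple only rescales $F$, as in Lemma~\ref{l:realize}.

Let $m_G(z)$ and $m_x(z,y)$ be the denominators of the linear forms which locally represent the homogenizations of $G$ and of $\Psi_x-h_x$. Write $D_G(z)=D(z,G(z))$, and define
\begin{equation}\label{eq:M}
\Mab=\Lambda(-G)+\sum_xV_x,\qquad V_x=\int_I\frac{v\phi_x}{m_x}\,dz+\int_{\partial I}vU_x-\int_IwU_x\,dz,
\end{equation}
where $m_x=m_x(z)$.

\begin{prop}\label{p:DF} We have
\[
\DF=\Mab+\int_Iv\Bigl(1-\frac1{m_G}\Bigr)D_G\,dz+\sum_x\iint_{h_x>0}v\Bigl(\partial_yh_x-\frac1{m_x(z,y)}\Bigr)\geq\Mab.
\]
\end{prop}

\begin{proof} The sum \eqref{eq:character} runs over the lattice points with $\lambda\geq1$ in the cone over $\{0\leq y\leq G(z)\}$. By Riemann--Roch, $\dim\cF^\lambda R_{k,j}$ equals $kD+1-\genus$, minus the fractional parts of the numbers $k(\Psi_x-h_x)$. This can fail only where $kD$ is bounded, and then by a bounded amount. Such points lie within bounded distance of the boundary of the cone, so they contribute $O(t^{-2})$.

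The fractional part at $x$ is equidistributed with mean $\frac12(1-1/m_x(z,y))$. To sum $kD$, we use the Euler--Maclaurin formula. Each face contributes half its integral for the lattice measure, with a minus sign for the omitted face $\lambda=0$. On the top face, the lattice measure carries a factor $1/m_G$. Integrating in $k$ gives the stated value of $b_0$, and
\[
2b_1=\int_Iv\Bigl(\frac{D_G}{m_G}-p\Bigr)dz+\int_{\partial I}v\int_0^GD\,dy+\iint v\Bigl(2-2\genus-\sum_x\Bigl(1-\frac1{m_x(z,y)}\Bigr)\Bigr).
\]
Now substitute
\[
\int_0^GD\,dy=pG-\sum_xU_x,\qquad p-D_G=\sum_x\int_0^G\partial_yh_x\,dy,
\]
and note that $m_x(z,y)=m_x(z)$ almost everywhere on $\{h_x=0\}$. This gives the formula. Where $h_x>0$, the derivative $\partial_yh_x$ is a positive integer multiple of $1/m_x(z,y)$, which gives the inequality.
\end{proof}

\section{Stability and existence}\label{s:stability}

By \eqref{eq:parts}, the first term of $\Mab$ is $\int F\,(-G'')$. If $\ell\leq0$, then clearly $V_x\geq\int v\phi_x/m_x$. The difficulty is to estimate $V_x$ when $\ell$ is positive somewhere.

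\subsection{A bound for $\ell$}

\begin{lemma}\label{l:bound} If $M$ is simple, then $z(r-z)w<rv$ on $I$.
\end{lemma}

\begin{proof} Apply Lemma~\ref{l:chart} with $f_*=f$, and drop the tildes. The claim becomes
\[
t(1-t)\ell<\alpha_0(1-t)+\alpha_1t\qquad(0\leq t\leq1).
\]
We have $\ell=\alpha_0\ell_0+\alpha_1\ell_1+\sigma\ell_*$, where the affine functions $\ell_0,\ell_1,\ell_*$ are defined by
\[
\int_0^1\ell_i\,l\,p\,dt=l(i)p(i),\qquad\int_0^1\ell_*\,l\,p\,dt=\int_0^1l\,dt\qquad\text{for all affine $l$.}
\]
Recall that $\sigma\leq0$. By the symmetry $t\mapsto1-t$, it suffices to prove that $(1-t)\ell_1<1$ and $\ell_*(1)\geq0$.

Taking $l=1-t$ shows that $\ell_1=c(t-t_0)$, where $t_0\in(0,1)$ is the barycentre of $(1-t)p\,dt$. Taking $l=t-t_0$ gives $c\int(t-t_0)^2p\,dt=(1-t_0)p(1)$. By concavity $p\geq p(1)t$, so
\[
(1-t)\ell_1\leq\frac c4(1-t_0)^2\leq\frac{(1-t_0)^3}{4\int_0^1(t-t_0)^2t\,dt}.
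\]
The denominator exceeds the numerator by $t_0(t_0^2-t_0+\frac13)>0$. This proves the first inequality.

Next, $\ell_*(1)p(1)=\int\ell_*\ell_1p\,dt=\int\ell_1\,dt=c(\frac12-t_0)$. Since $p/t$ is nonincreasing, we have $\int(1-2t)\,t(1-t)\,(p/t)\,dt\geq0$. This says that $t_0\leq\frac12$.
\end{proof}

\subsection{The fibrewise inequality}

In the next lemma, $w$ may be any continuous function for which $\Lambda$ vanishes on affine functions. Then $F$ and $\Mab$ are defined by \eqref{eq:F} and \eqref{eq:M}.

\begin{lemma}\label{l:fibre} Suppose that $M$ is simple, that $F\geq0$, and that $z(r-z)w\leq\theta rv$ for a constant $\theta\in[0,1)$. Then
\begin{equation}\label{eq:key}
\Mab\geq\int F\,\frac{D_G}p\,(-G'')+(1-\theta)\sum_x\int_Iv\phi_x\,dz.
\end{equation}
\end{lemma}

\begin{proof} Fix $x$ and write $h=h_x$. We slice along the curves $y=G(z)-\tau p(z)$, for $\tau\geq0$. Let $u_\tau(z)$ and $c_\tau(z)$ be the values of $h$ and $\partial_yh$ on such a curve. Then
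\[
\int_0^\infty u_\tau\,d\tau=\frac{U_x}p,\qquad\int_0^\infty p\,1_{u_\tau>0}\,d\tau=\phi_x,\qquad\int_0^\infty c_\tau\,d\tau=\frac{h(z,G)}p.
\]
Since $m_x=1$, we have $V_x=\int v\phi_x+\Lambda(U_x/p)-\sigma\int vU_x/p$. Introduce the measures $\rho_\tau=u_\tau''-c_\tau G''$. By \eqref{eq:parts},
\[
V_x=\int F\,\frac{h(z,G)}p\,G''+\int_0^\infty\Bigl(\int F\,d\rho_\tau-\sigma\int_Ivu_\tau\,dz+\int_{u_\tau>0}vp\,dz\Bigr)d\tau.
\]
Summing over $x$, we see that \eqref{eq:key} follows once we prove, for almost all $\tau$, that
\begin{equation}\label{eq:slice}
\int F\,d\rho-\sigma\int_Ivu\,dz\geq-\theta\int_{u>0}vp\,dz,\qquad u=u_\tau,\quad\rho=\rho_\tau.
\end{equation}

We claim that
\begin{equation}\label{eq:rho}
\rho\geq u''\qquad\text{and}\qquad\rho\geq\Psi_x''.
\end{equation}
The first inequality holds because $c_\tau\geq0$ and $G''\leq0$. Away from the corners of $G$ and $p$, the curve is straight, so the second follows from the convexity of $h-\Psi_x$. Now exclude the finitely many $\tau$ for which the point of the curve above such a corner lies on a non-vertical crease of $h$. Near each of these points, $h=cy+\beta(z)$ with $c\geq0$ and $\beta-\Psi_x$ convex. Hence $\rho=\beta''-c\tau p''\geq\Psi_x''$ there too.

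If the fibre over $x$ is irreducible, then $\rho\geq0$ and \eqref{eq:slice} is clear. Otherwise $\Psi_x''=-\delta_a$ for some $a\in(0,r)$. If $u(a)=0$, then $a$ is a minimum of $u$, so again $\rho\geq0$. Suppose then that $u(a)>0$, and let $[\alpha,\beta]$ be the closure of the component of $\{u>0\}$ containing $a$.

Let $\psi$ be the largest function on $[\alpha,\beta]$ with $\psi\leq F$ and $\psi''\geq\sigma v$. Explicitly, if $\Phi''=\sigma v$, then $\psi-\Phi$ is the convex envelope of $F-\Phi$. Since $\sigma\leq0$, the zero function is a competitor, so $\psi\geq0$. Either $\psi(a)=F(a)$, or $a$ lies in an interval at whose ends $\psi=F$, and inside which $(F-\psi)''=-wp$. The Green function of any subinterval of $I$, with one argument equal to $z$, lies between $0$ and $z(r-z)/r$. In either case, therefore,
\begin{equation}\label{eq:gap}
(F-\psi)(a)\leq\theta\int_\alpha^\beta vp\,dz.
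\end{equation}
Splitting $F=\psi+(F-\psi)$ on $[\alpha,\beta]$ and using \eqref{eq:rho}, we get
\[
\int F\,d\rho\geq\int_{[\alpha,\beta]\cap(0,r)}\psi\,u''-(F-\psi)(a).
\]

It remains to integrate by parts. If $\alpha>0$, then $u(\alpha)=0$ and $u'(\alpha-)\leq0$, so the atom of $u''$ at $\alpha$ dominates the boundary term $-\psi(\alpha)u'(\alpha+)$. If $\alpha=0$, then $\psi(0)=0$, and the boundary term is $\psi'(0)u(0)\geq0$. The same holds at $\beta$. Thus the last integral is at least $\int_\alpha^\beta u\,\psi''\geq\sigma\int_Ivu\,dz$. Together with \eqref{eq:gap}, this proves \eqref{eq:slice}.
\end{proof}

\subsection{Uniform stability}

The reduced non-archimedean $J$-functional of a test configuration is the maximum weight minus the mean weight, minimized over real twists. In our notation,
\[
\JJ=\inf_{l\text{ affine}}\Bigl(\max_I(G-l)-\frac{\int_I\bigl(p(G-l)-\sum_xU_x\bigr)dz}{\int_Ip\,dz}\Bigr).
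\]

\begin{lemma}\label{l:uniform} Suppose that $M$ is simple or $\ell\leq0$, and that $F>0$ on $(0,r)$. Then there is $\delta>0$ such that $\Mab\geq\delta\JJ$ for all test configurations.
\end{lemma}

\begin{proof} Let $\Xi=z^2(r-z)^2$, so that $F\geq\eps\Xi$ for small $\eps>0$. We first show that $\Mab$ dominates a fixed positive multiple of
\[
Q=\int\Xi\,(-G'')+\sum_x\int_I\phi_x\,dz.
\]
If $\ell\leq0$, this is immediate from \eqref{eq:M}. If $M$ is simple, replace $w$ by $w+\eps\Xi''/p$. This replaces $F$ by $F-\eps\Xi$, and $\Mab$ by a functional $\Mab_\eps$ with
\[
\Mab=\Mab_\eps+\eps\int\Xi\,(-G'')+\eps\sum_x\int_I\Xi''\,\frac{U_x}p\,dz.
\]
By Lemma~\ref{l:bound}, Lemma~\ref{l:fibre} applies to $\Mab_\eps$ for all small $\eps$, with a fixed $\theta<1$. Since $U_x\leq p\phi_x$, the claim follows on taking $\eps$ small.

Now let $l\geq G$ be an affine function touching $G$ at $r/2$. Then $\max(G-l)=0$, and $\int_I(l-G)\,dz\leq\frac12\int\min(z,r-z)^2(-G'')$. Hence $\JJ$ is at most a fixed multiple of $Q$.
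\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

(i) Necessity is Proposition~\ref{p:necessary}. For sufficiency we use the following result (\cite[Thm.~C]{Tru} and \cite[Thm.~B, Cor.~C]{JP}). Let a polarized manifold be given, with a maximal torus and two smooth positive weights. Suppose that the relative weighted Donaldson--Futaki invariant is at least $\delta\JJ$ on all smooth equivariant test configurations, for some $\delta>0$. Then the polarization contains a weighted extremal metric. We take the weights $f^{-3}$ and $f^{-5}$, for which these are the $(f,4)$-extremal metrics.

Let $(\cX,\cA)$ be such a test configuration, compactified over $\C P^1$. By continuity and homogeneity, we may assume that $\cA$ is an ample line bundle, after rescaling $L$. For an invariant K\"ahler form $\Omega\in2\pi c_1(\cA)$, the invariant in question is~\cite{Lah}
\begin{equation}\label{eq:lahdili}
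\int_\cX\bigl(2w-\Scal_v(\Omega)\bigr)\frac{\Omega^3}{3!}+8\pi\int_Mv\,\frac{\omega^2}{2!}.
\end{equation}
Its identification with $\DF$ is the comparison made in~\cite{ACL}; we recall the argument. The equivariant Riemann--Roch theorem on $\cX$ gives
\[
(2\pi)^3\sum_{k,j}e^{-tkf(j/k)}\dim H^0(\cX,k\cA)_j=\frac6{t^4}\int_\cX f^{-4}\frac{\Omega^3}{3!}+\frac1{2t^3}\int_\cX\Scal_v(\Omega)\frac{\Omega^3}{3!}+O(t^{-2}).
\]
Also $\dim H^0(\cX,k\cA)_j=\sum_{\lambda\geq0}\dim\cF^\lambda R_{k,j}$. Comparing with \eqref{eq:character}, we find that the integral of $\Scal_v(\Omega)$ is $4(2\pi)^3(b_1+\int_Ivp\,dz)$. The integral of $w$ is $(2\pi)^3\iint wD$. Hence \eqref{eq:lahdili} equals $2(2\pi)^3\DF$. Proposition~\ref{p:DF} and Lemma~\ref{l:uniform} now give the required inequality.

\smallskip
(ii) Let $a\in(0,r)$ be rational. Take all $h_x=0$ and $G=C-n(z-a)_+$, where $n$, $na$ and $C\gg0$ are positive integers. This test configuration has reducible central fibre, so it is not a product, and $\DF=nF(a)$. Thus stability forces $F(a)>0$.

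Conversely, suppose that $F>0$ at the rational points, so that $F\geq0$. If $M$ is simple, then \eqref{eq:key} holds for some $\theta<1$, by Lemmas~\ref{l:bound} and~\ref{l:fibre}. If $\ell\leq0$, it follows directly from \eqref{eq:M}. Hence $\DF\geq\Mab\geq0$. If $\DF=0$, then every $\phi_x$ vanishes, so $h_x=0$ and $D=p$. The corners of $G$ are rational, so \eqref{eq:key} forces $G$ to be affine. Proposition~\ref{p:DF} then gives $m_G=1$, and the configuration is a product.

\smallskip
(iii) We may take $f$ rational. Apply Lemma~\ref{l:chart} with $f_*=f$, and drop the tildes. Then $F''=\sigma-\ell p$, and $F$ is piecewise polynomial of degree $\leq4$, with rational coefficients and rational break points. Suppose that $F$ is positive at the rational points of $(0,1)$, but vanishes at an irrational $t_0$. Then $t_0$ is a double root, and so is its Galois conjugate. After replacing $t$ by $1-t$ if necessary, we have near $t_0$
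\[
F=c\bigl((t-t_*)^2-e^2\bigr)^2,\qquad -\ell p=12c(t-t_*)^2-4ce^2-\sigma,
\]
where $c,e>0$ and $t_0=t_*+e$.

The second polynomial is a product of real affine functions, so $\sigma\geq-4ce^2$. As $\sigma\leq0$, both of its roots are less than $t_0$. One of them is the zero of $\ell$, so $-\ell$ is positive and increasing on $[t_0,1]$. By concavity, $p(t)\geq p(t_0)(1-t)/(1-t_0)$ on this interval. Since $-(\ell p)(t_0)=8ce^2-\sigma$, we obtain
\[
F(1)=\int_{t_0}^1(1-t)(\sigma-\ell p)\,dt\geq(1-t_0)^2\Bigl(\frac\sigma2+\frac{8ce^2-\sigma}3\Bigr)=\frac{(1-t_0)^2}6(\sigma+16ce^2)>0.
\]
This contradicts $F(1)=0$. \qed

\begin{proof}[Proof of Corollary~\textup{\ref{cor:elliptic}}] Here $\sigma=0$, so $F''=-\ell pf^{-5}$ changes sign at most once. The function $F$ vanishes at the ends of $I$ and is positive near them. If it were nonpositive at an interior point, $F''$ would take negative, positive and negative values in turn.
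\end{proof}

\begin{rem} Some hypothesis on the fibres is needed in Theorem~\ref{thm:criterion}. Let $B$ be elliptic and $f=1$. Blow up one fibre five times along a fixed section, so that $\Psi_x=-\sum_{i=1}^5(z-z_i)_+$ and $p=d+\Psi_x$. Choose the $z_i$ so near $r/2$ that $\sum_iz_i(r-z_i)>r^2$. Since $\sigma=0$, we have $F>0$ as above. Now take $G=c$ and $h_x=(y+\Psi_x)_+$, for a large integer $c$. Then $\DF=V_x$, with $\phi_x=c+\Psi_x$ and $U_x=\phi_x^2/2$. As $d\to\infty$, we have $\ell\to2/r$, and $\DF$ tends to
\[
\int_I\phi_x\,dz+\int\frac{z(r-z)}r\,U_x''=c\Bigl(r-\frac1r\sum_iz_i(r-z_i)\Bigr)+O(1).
\]
This is negative for large $c$, so $(M,L)$ is relatively K-unstable for large $d$.
\end{rem}

\section{Stable cones without extremal metrics}\label{s:examples}

We now prove Theorem~\ref{thm:counter}. In each case we construct data with $M$ simple or $\ell\leq0$, for which $F$ is positive on $(0,r)$ except for one irrational zero. Theorem~\ref{thm:criterion}(ii) then gives stability, and Proposition~\ref{p:necessary} excludes an extremal metric.

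\subsection{Minimal ruled surfaces}

Let $d=\deg\cL>0$ and $\sigma=2-2\genus<0$. Choose $L$ with $p=1+dz$, where $r$ is large and $p(r)$ is not a square. As $r\to\infty$, the extremal function for $f=1$ satisfies
\[
r^{-2}F(rz)\longrightarrow d\,z^3(1-z)+\tfrac12\sigma z^2(1-z)^2.
\]
So $F$ is negative somewhere, as in~\cite{TF}. For $f=p$, on the other hand, Lemma~\ref{l:chart} shows that $\tilde F$ is a cubic, so the boundary conditions force $F>0$.

The function $F$ depends continuously on $f$ in $C^1(I)$. Hence, on the segment between these two choices, there is an $f$ for which $F\geq0$ has an interior zero $z_0$. The quartic $f^3F$ is then $cz(r-z)(z-z_0)^2$. Its derivatives at $0$ and $r$ are $p(0)$ and $-p(r)$, so
\[
(r-z_0)/z_0=\sqrt{p(r)/p(0)}.
\]
Thus $z_0$ is irrational. This proves Theorem~\ref{thm:counter}(i).

\subsection{A smooth polarized surface}

Let $I=[0,6]$ and $f=1$. For a small rational $\gamma>0$, put $\ell=-12\gamma z\leq0$ and
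\begin{align*}
p&=z+8-\kappa_-(1-z)_+-\nu_-(2-z)_+-\nu_+(z-4)_+-\kappa_+(z-5)_+,\\
\sigma&=-\nu_-1_{(1,2)}-\nu_+1_{(4,5)}.
\end{align*}
Let $F$ be the solution of $F''=\sigma-\ell p$ with
\[
F=\gamma\,(z^2+8z-32)^2\quad\text{on }[2,4].
\]
This is consistent, because the second derivative of the quartic is $12\gamma z(z+8)$. Its only zero in $[2,4]$ is $4\sqrt3-4$. Integrating, the boundary conditions in \eqref{eq:F} become
\begin{align*}
F(0)&=\gamma(1024-\kappa_--16\nu_-)-\tfrac32\nu_-=0,\\
F'(0)&=\gamma(-512+2\kappa_-+16\nu_-)+\nu_-=8-\kappa_--2\nu_-,\\
F(6)&=\gamma(2704-11\kappa_+-80\nu_+)-\tfrac32\nu_+=0,\\
-F'(6)&=\gamma(-2080+34\kappa_++128\nu_+)+\nu_+=14-\kappa_+-2\nu_+.
\end{align*}
This linear system for $\kappa_\pm,\nu_\pm$ is nonsingular at $\gamma=0$. For small rational $\gamma$ it therefore has a rational solution. We find $\kappa_-=8+O(\gamma)$ and $\kappa_+=14+O(\gamma)$, and, up to $O(\gamma^2)$,
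\[
\nu_-=\tfrac{2032}3\gamma,\qquad\nu_+=1700\gamma,\qquad p(0)=F'(0)=\tfrac{544}3\gamma,\qquad p(6)=-F'(6)=96\gamma.
\]
Thus $\kappa_\pm>\nu_\pm>0$, and the concave function $p$ is positive on $I$. Lemma~\ref{l:realize} realizes these data on a smooth polarized surface over an elliptic curve.

On $[0,1]$ and $[5,6]$ the function $F$ is convex, so the boundary conditions make it positive on $(0,1]$ and $[5,6)$. On $(1,2)$ we have $F''\leq240\gamma-\nu_-<0$, and on $(4,5)$ we have $F''\leq780\gamma-\nu_+<0$. As $F$ is positive at the ends of these two intervals, it is positive on them. Hence $4\sqrt3-4$ is the only interior zero of $F$. This proves Theorem~\ref{thm:counter}(ii).

\subsection{Constant scalar curvature}

We work in a chart $t\in[0,1]$ as in Lemma~\ref{l:chart}, without tildes. Given parameters $\delta,\eps,\eta$ and $y_i,\lambda_i$ for $1\leq i\leq4$, put
\begin{gather*}
f=1-\eps t,\qquad u=1-\eps+\delta\eta,\qquad C=6u^2/\eps,\qquad s=C+4u,\\
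t_i=1-\delta y_i,\qquad f_i=f(t_i),\qquad p=1-\sum_i\frac{\lambda_i}{\delta y_i}(t-t_i)_+,\\
F=\frac1{f^2}\Bigl(t(f-ut)^2-\frac C6\sum_i\frac{\lambda_i}{\delta y_if_i^2}(t-t_i)_+^3\Bigr).
\end{gather*}
We have $(t^2/f)''=2f^{-3}$ and $((t-a)^3/f^2)''=6(t-a)f(a)^2f^{-4}$. Hence
\[
F''=-sf^{-3}+Cpf^{-4},\qquad F(0)=0,\qquad F'(0)=1.
\]
This is the equation of Lemma~\ref{l:chart} with $\sigma=-s$, $\ell=-Cf$ and $\alpha_0=1$. At $t=1$, the condition $F(1)=0$ is equivalent to $E=0$, and then $-f(1)^3F'(1)=\delta b$, where
\[
E=\eps\eta^2-u^2\sum_i\frac{\lambda_iy_i^2}{f_i^2},\qquad
b=(1-\eps)\Bigl(\frac C2\sum_i\frac{\lambda_iy_i}{f_i^2}-\eta(2+3\delta\eta)\Bigr).
\]

\begin{lemma}\label{l:arith} There are parameters such that $E=0$, the numbers $\delta,y_i,\lambda_i,s,b$ are positive and rational, $\eta$ is irrational, and
\[
0<\eps<1,\qquad\textstyle\sum_i\lambda_i<1,\qquad y_i<\eta/(1+\delta\eta),\qquad\eta>1.
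\]
\end{lemma}

\begin{proof} We look for $\eps,\eta$ in $\Q(\sqrt2)$. Their conjugates must satisfy the same equations, though not the inequalities. So we first solve, over $\R$, the system
\begin{equation}\label{eq:double}
s=s',\qquad E=0,\qquad E'=0,\qquad b=b',
\end{equation}
where a prime means that $(\eps,\eta)$ is replaced by a second pair $(\eps',\eta')$.

\emph{Step 1.} Fix $\eps=\frac13$, take distinct rational $y_i$ close to $1$, and let all $\lambda_i$ equal $\lambda$. Write $m_k=\lambda\sum_iy_i^k$. At $\delta=0$ we have $u=f_i=1-\eps$, and
\[
s=6/\eps-8+2\eps,\qquad E=\eps\eta^2-m_2,\qquad b=(1-\eps)(3m_1/\eps-2\eta).
\]
The first three equations of \eqref{eq:double} are solved by $\eps'=9$, $\eta=\sqrt{3m_2}$ and $\eta'=\frac13\sqrt{m_2}$. The fourth becomes
\[
13\,m_1=(8+2\sqrt3)\sqrt{m_2},
\]
which has a unique positive root $\lambda$. Each of $\eps',\eta,\eta',\lambda$ is in turn a simple root of its equation, so the Jacobian in these variables is invertible. As the $y_i$ tend to $1$, the values tend to
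\[
\textstyle\sum_i\lambda_i=\bigl(\frac{8+2\sqrt3}{13}\bigr)^2\approx0.78,\qquad\eta\approx1.53,\qquad\eta'\approx0.29,\qquad b\approx2.63,\qquad s=\frac{32}3.
\]
By the implicit function theorem, \eqref{eq:double} has a nearby solution for small $\delta$. Fix one, with $\delta>0$ rational. It satisfies all the required inequalities.

\emph{Step 2.} The last three equations of \eqref{eq:double} are affine in $(\lambda_1,\ldots,\lambda_4)$, and we claim that they have rank $3$. A relation between their linear parts gives constants $c_1,c_2,c_3$ such that
\[
\frac{c_1y+c_3(1-\eps)C}{(1-\eps+\eps\delta y)^2}+\frac{c_2y-c_3(1-\eps')C'}{(1-\eps'+\eps'\delta y)^2}
\]
vanishes at the four points $y_i$. Its numerator has degree $\leq3$, so it vanishes identically. The two denominators have different roots, so $c_1=c_2=c_3=0$.

\emph{Step 3.} The pair $(s,u)$ determines $\eps=6u^2/(s-4u)$ and $\eta=(u+\eps-1)/\delta$. The field $\Q(\sqrt2)$ is dense in $\R^2$ under its two embeddings. So we may perturb $(s,u,u')$ to make $s$ rational, and $u,u'$ conjugate elements of this field. Then $(\eps',\eta')$ is conjugate to $(\eps,\eta)$, and $\eta$ is irrational because $\eta\neq\eta'$.

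By Step 2, the equations $E=E'=b-b'=0$ still define an affine line passing near the original $(\lambda_i)$. This line is invariant under conjugation, so its rational points are dense in it. At such a point $E=0$ and $b=b'\in\Q$. The inequalities persist if the perturbation is small.
\end{proof}

With these parameters, $f$ and $p$ are positive, $p$ is concave with rational data, and $\sigma=-s$ is rational and negative. The boundary condition at $t=1$ holds with the positive rational number $\alpha_1=\delta b/p(1)$. Lemma~\ref{l:chart} converts these data into a solution of \eqref{eq:F} by a rational change of variable. Lemma~\ref{l:realize} then realizes them on a simple surface. Since $\ell=-Cf$, the Futaki invariant vanishes.

It remains to locate the zeros of $F$. The irrational number $t_0=1/(1+\delta\eta)$ is less than every $t_i$. So $F=t(1-t/t_0)^2/f^2$ on a neighbourhood of $[0,t_0]$, and $F''(t_0)>0$. The set where $F''\geq0$ is $\{Cp-sf\geq0\}$, which is an interval because $p$ is concave. On $[t_0,1]$, therefore, $F$ is first convex and then concave. Since $F(t_0)=F'(t_0)=F(1)=0$, it is positive on $(t_0,1)$. Thus $t_0$ is the only interior zero of $F$, and this proves Theorem~\ref{thm:counter}(iii). \qed

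\end{document}
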